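\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Invariant measures of forced standard maps]{Hyperbolicity of all invariant measures for quasi-periodically forced standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose the kick of the standard map with large parameter $k$ is modulated quasi-periodically by a small, typical, real analytic function. We show that the entropy $h$ and the Lyapunov exponent $\lambda$ of \emph{every} ergodic invariant measure satisfy $h\le 2\lambda-(1-o(1))\log k$, and that this is sharp. In particular the smallest exponent is $(\frac12+o(1))\log k$, and there are no KAM tori. The volume is the only equilibrium measure of the geometric potential, and it is isomorphic to the product of a Bernoulli scheme and the driving rotation.
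\end{abstract}

\maketitle

\section{Statements}

Let $\T:=\R/2\pi\Z$. For $K\in\C$, define an area preserving diffeomorphism of $\T^2$ by
$$
f_K(x,y):=\bigl(y,\ 2y-x+\im(Ke^{iy})\bigr).
$$
For real $K=k$ this is the standard map. The modulus and the argument of $K$ are the strength and the phase of the kick. Given $\alpha\in\T^d$ and a smooth $K:\T^d\to\C$, the \emph{forced standard map} is
$$
F:\T^d\times\T^2\to\T^d\times\T^2,\qquad F(\theta,z):=\bigl(\theta+\alpha,\ f_{K(\theta)}(z)\bigr).
$$
It preserves the normalized volume $m$. The Lyapunov exponents of an ergodic measure $\mu$ are $d$ zeroes, which come from the rotation, and two fiber exponents $\pm\lambda(\mu)$, where $\lambda(\mu)\ge0$. We call $\mu$ \emph{hyperbolic} if $\lambda(\mu)>0$.

We choose the forcing once and for all, as follows. Fix $0<\beta<d$, and let
$$
\zeta(\theta):=\sum_{\ell\in\Z^d}e^{-|\ell|^\beta}g_\ell\, e^{i\ell\cdot\theta},
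$$
where $|\ell|$ is the maximum norm and $g_\ell$ are independent standard complex Gaussians. Almost surely $\zeta$ is smooth. It is real analytic if $\beta\ge1$, which is allowed when $d\ge2$. Let $\rho_J$ be the length of the largest gap in the set $\{\ell\cdot\alpha:|\ell|\le2^J\}\subset\T$. We call $\alpha$ \emph{admissible} if the rotation by $\alpha$ is minimal and $\sum_J2^{\beta J}\rho_J<\infty$. Almost every $\alpha$ is admissible (Lemma \ref{LemAdm}).

\begin{thm}\label{ThmMain}
Suppose $\alpha$ is admissible and $0<\delta\le\frac15$. There is $k_0$ with the following property. Let $k\ge k_0$, let $k^{-\delta^2/60}\le\e\le1$, and let $\overline K:\T^d\to\C$ be smooth with $k\le|\overline K|\le2k$ (for example $\overline K\equiv k$). Then with probability at least $1-\delta$, the map $F$ with forcing $K=\overline K+\e\zeta$ satisfies the following.
\begin{enumerate}
\item For every ergodic invariant probability measure $\mu$,
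\begin{equation}\label{Main}
h_\mu(F)\le2\lambda(\mu)-(1-\delta)\log k .
\end{equation}
In particular, $\lambda(\mu)\ge\frac12(1-\delta)\log k$.
\item The volume is ergodic, and $\lambda(m)\ge(1-\delta)\log k$. It is the only equilibrium measure of $-\log J_u$, where $J_u$ is the unstable Jacobian.
\item $(F,m)$ is isomorphic to the product of a Bernoulli scheme and the rotation by $\alpha$.
\end{enumerate}
\end{thm}

A KAM torus carries a measure with $\lambda=0$, so by (1) there are none. Inequality \eqref{Main} is optimal: as $k\to\infty$, the set of pairs $(\lambda(\mu),h_\mu(F))/\log k$ converges to the triangle with vertices $(\frac12,0)$, $(1,0)$, $(1,1)$, see \S\ref{SecSharp}. This determines the pressure of $-t\log J_u$ to leading order for all $t$. The limit has a corner at $t=2$, see \S\ref{SecPressure}.

Pesin \cite{Pe} showed that the hyperbolic ergodic components of a smooth measure are Bernoulli up to a finite rotation. Sarig \cite{Sa} extended this to equilibrium measures with positive entropy on surfaces. These theorems do not say how much of a given system is hyperbolic, and the standard map is the test case for that question. Its metric entropy is positive for all large $k$ by a recent theorem of OpenAI \cite{OAI}, and Slijep\v cevi\'c \cite{Sl} showed that it equals $\log k+O(1)$. On the other hand, Duarte \cite{Du} found elliptic islands for a residual set of large $k$. Carleson conjectured that for most large $k$ there are no islands, see \cite{Ca,DS}.

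Theorem \ref{ThmMain} proves the analogue of this conjecture, in a sharp quantitative form, under quasi-periodic forcing. Kicked rotors modulated by two frequencies were introduced in \cite{CGS}. We do not prove Carleson's conjecture itself; \S\ref{SecOpen} explains what is missing.

Earlier results on forced standard maps, as far as we know, use a driving system with positive entropy. Blumenthal, Xue and Young \cite{BXY} treated independent noise, Berger and Carrasco \cite{BC} treated driving by an Anosov map, and Obata \cite{Ob1} proved that the latter example is stably ergodic. These results concern almost every orbit. Inequality \eqref{Main} concerns all invariant measures, including singular ones with zero entropy.

The proof has three steps:
\begin{enumerate}
\item {\bf Negative moments:} We bound the average of $|\partial x_n/\partial x_0|^{-s}$ for $s$ close to one. We do this first with independent noise, and then trade the noise for Fourier modes of $\zeta$, one scale at a time.
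\item {\bf From moments to measures:} An invariant measure which violates \eqref{Main} would make this average too large.
\item {\bf Hopf's argument and Ornstein theory:} Orbits with large exponents have long stable and unstable curves, and these are tangent to Lipschitz line fields. This gives parts (2) and (3).
\end{enumerate}

\subsection*{Notation} A \emph{standard complex Gaussian} has independent standard normal real and imaginary parts. Tori carry normalized Lebesgue measure, and $\cH$ is the $\sigma$-algebra generated by $\theta$. We write $F^j(\theta,z)=(\theta+j\alpha,f^j_\theta z)$ and $f_\theta^jz=(x_{j-1},x_j)$. With $K_j:=K(\theta+j\alpha)$,
\begin{equation}\label{Rec}
x_{j-1}+x_{j+1}=\phi_j(x_j),\qquad\text{where }\phi_j(x):=2x+\im(K_je^{ix}).
\end{equation}
The linearized equation is
\begin{equation}\label{Lin}
\psi_{j-1}+\psi_{j+1}=v_j\psi_j,\qquad\text{where }v_j:=\phi_j'(x_j)=2+\re(K_je^{ix_j}).
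\end{equation}

\section{Step One: Negative moments}\label{SecMoments}

Fix $\frac12<s<1$. In this section $C$ denotes constants which depend only on $s,d,\beta,\alpha$.

Given $K_0,\dots,K_{n-1}\in\C$, let $D_n:=\partial x_n/\partial x_0$, viewed as a function of $z=(x_{-1},x_0)$. It solves \eqref{Lin} with $D_{-1}=0$ and $D_0=1$. Thus $D_n$ is the determinant of the tridiagonal matrix with diagonal $v_0,\dots,v_{n-1}$ and ones next to the diagonal, and
\begin{equation}\label{Trivial}
|D_n|\le\prod_{j<n}(3+|K_j|).
\end{equation}
For $0<\sigma\le1$ and independent standard complex Gaussians $\xi_j$, set
\begin{align*}
Z(K_0,\dots,K_{n-1})&:=\int_{\T^2}|D_n|^{-s}dz,\\
Z^\sigma(K_0,\dots,K_{n-1})&:=\E\,Z(K_0+\sigma\xi_0,\dots,K_{n-1}+\sigma\xi_{n-1}).
\end{align*}
For a function $K:\T^d\to\C$, we write $Z_n(K,\theta)$ and $Z_n^\sigma(K,\theta)$ for these quantities evaluated at $K(\theta),\dots,K(\theta+(n-1)\alpha)$. Negative moments of order less than one are a standard tool in Anderson localization \cite{AM}.

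\subsection{Independent noise}
In the noisy system $x_j$ depends only on $z$ and $\xi_0,\dots,\xi_{j-1}$. Write $\xi_je^{ix_j}=\xi_j'+i\xi_j''$. By rotation invariance, all the $\xi_j',\xi_j''$ are independent standard normal variables, independent of $z$. The system becomes
$$
x_{j+1}=\phi_j(x_j)-x_{j-1}+\sigma\xi_j'',\qquad v_j=\phi_j'(x_j)+\sigma\xi_j'.
$$
We use two features of this form. The variables $\xi'_j$ are independent of all the positions. Given the past, $x_{j+1}$ has a density bounded by $C/\sigma$.

\begin{lem}\label{LemNoise}
There is $A=A(s)\ge1$ such that the following hold for all $0<\sigma\le1$ and $n,n'\ge1$.
\begin{enumerate}
\item For all $K_j\in\C$,
$$
Z^\sigma(K_0,\dots,K_{n+n'+1})\le A\sigma^{-4}\,Z^\sigma(K_0,\dots,K_{n-1})\,Z^\sigma(K_{n+2},\dots,K_{n+n'+1}).
$$
\item If $k\ge100$ and $\frac k2\le|K_j|\le3k$ for all $j$, then $Z^\sigma(K_0,\dots,K_{n-1})\le(A\sigma^{-2}k^{-s})^n$.
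\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $D_L$ and $D_R$ be the determinants of the blocks to the left and to the right of the sites $n,n+1$. Almost surely they are not zero. By Schur's formula the full determinant equals
$$
D_LD_R\bigl[(v_n-c_L)(v_{n+1}-c_R)-1\bigr],
$$
where $c_L,c_R$ depend only on the respective blocks. We have $\E|a+\sigma\xi'|^{-s}\le C\sigma^{-s}$ for every $a\in\R$. Integrating over $\xi'_{n+1}$ and then over $\xi'_n$, we see that the bracket contributes at most $C\sigma^{-2s}$.

The right block is determined by $(x_{n+1},x_{n+2})$ and by its own noise. Given the left block, this pair has density at most $C\sigma^{-2}$. Part (1) follows.

(2) At the cost of a factor $(C/\sigma)^n$, we may assume that $x_0,\dots,x_{n-1}$ are independent and uniform. Then the $v_j$ are independent, and each is the sum of an arcsine variable and $\sigma\xi_j'$. Let $e_j^\pm:=2\pm|K_j|$, so that $\frac k4\le|e_j^\pm|\le4k$. The density of $v_j$ at $v$ is at most
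\begin{equation}\label{Density}
C\sigma^{-1}k^{-1/2}\sum_\pm(1+|v-e_j^\pm|)^{-1/2}.
\end{equation}
Its peaks at $e_j^\pm$ rule out a bound $\E|v_j-c|^{-s}\lesssim k^{-s}$ which is uniform in $c$. We absorb them in the weight
$$
V_j(c):=\sum_\pm\Bigl(\frac{k}{1+|c-e_j^\pm|}\Bigr)^{s-1/2}.
$$
We claim that for every $c\in\R$, with $u:=v_j-c$,
\begin{equation}\label{Weight}
\E|u|^{-s}\le C\sigma^{-1}k^{-s}V_j(c),\qquad \E\bigl[|u|^{-s}V_{j+1}(1/u)\bigr]\le C\sigma^{-1}k^{-s}V_j(c).
\end{equation}
The first bound follows from \eqref{Density} and $\int_\R(1+|t|)^{-1/2}|t-a|^{-s}dt\le C(1+|a|)^{1/2-s}$.

For the second bound, note that $V_{j+1}(1/u)\le C$ when $|u|\ge8/k$, so the first bound handles this range. When $|u|<8/k$, the density of $u$ is at most $C\sigma^{-1}k^{-s}V_j(c)$, by \eqref{Density} and because $s<1$. The substitution $u=1/(kt)$ gives
$$
\int_{|u|<8/k}|u|^{-s}V_{j+1}(1/u)\,du\le k^{s-1}\sum_\pm\int_{|t|>1/8}|t|^{s-2}\Bigl|t-\frac{e^\pm_{j+1}}k\Bigr|^{1/2-s}dt\le C.
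$$
This proves \eqref{Weight}.

Let $c_j:=D_{j-1}/D_j$. Then $c_0=0$, $D_{j+1}=D_j(v_j-c_j)$ and $c_{j+1}=1/(v_j-c_j)$. By the second bound, $\E[|D_j|^{-s}V_j(c_j)]$ grows by a factor of at most $C\sigma^{-1}k^{-s}$ at each step. It starts from $V_0(0)\le4$. Using the first bound at the last step, we get $\E|D_n|^{-s}\le4(C\sigma^{-1}k^{-s})^n$.
\end{proof}

\subsection{Independent noise inside the forcing}
We now split $\zeta$ into layers, each of which is exactly independent noise along orbit segments of a certain length. Varying a sampling function scale by scale is an idea from the spectral theory of quasi-periodic operators \cite{Chan,Chu}.

\begin{lem}\label{LemAdm}
Lebesgue almost every $\alpha\in\T^d$ is admissible.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the Dirichlet kernel of degree $2^J$, normalized so that $\mathcal D(0)=1$. Then $\int|\mathcal D|\le CJ2^{-J}$. The Erd\H os--Tur\'an inequality \cite{KN} gives
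$$
\rho_J\le C2^{-dJ}+C\sum_{j=1}^{2^{dJ}}\frac1j\prod_{i=1}^d|\mathcal D(j\alpha_i)|.
$$
So $\int\rho_J\,d\alpha\le CJ^{d+1}2^{-dJ}$. Since $\beta<d$, the series $\sum2^{\beta J}\rho_J$ has finite integral.
\end{proof}

\begin{lem}\label{LemQuad}
Suppose all the gaps of a finite set $T\subset\T$ have length at most $\rho$, and $2N\rho<1$. Then there is a probability vector $(w_t)_{t\in T}$ such that $\sum_tw_te^{ijt}=0$ for $0<|j|\le N$.
\end{lem}

\begin{proof}
Otherwise a hyperplane separates the origin from the points $(e^{ijt})_{j=1}^N\in\C^N$, $t\in T$. This gives a real trigonometric polynomial $p$ of degree at most $N$ which has mean zero and is positive on $T$. On each gap $I$, the negative part of $p$ satisfies $p^-\le\int_I|p'|$. By Bernstein's inequality in $L^1$,
$$
0<\int p^-\le\rho\int|p'|\le\rho N\int|p|=2\rho N\int p^-,
$$
a contradiction.
\end{proof}

Let $N_J$ be the largest power of two such that $N_J\rho_J\le\frac14$. These numbers are defined for all large $J$, they are non-decreasing, they tend to infinity, and
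\begin{equation}\label{Summable}
\sum_J2^{\beta J}/N_J\le8\sum_J2^{\beta J}\rho_J<\infty .
\end{equation}
Fix $J_0\ge1$ with $N_{J_0}\ge4$. For $J\ge J_0$, Lemma \ref{LemQuad} provides a probability vector $(w_{J,\ell})_{|\ell|\le2^J}$ such that $\sum_\ell w_{J,\ell}e^{ij\ell\cdot\alpha}=0$ for $0<|j|\le N_J$. With new independent standard complex Gaussians $g_{J,\ell}$, let
$$
\zeta_J(\theta):=\tau_J\sum_{|\ell|\le2^J}\sqrt{w_{J,\ell}}\,g_{J,\ell}\,e^{i\ell\cdot\theta},\qquad\text{where }\tau_J:=\e\,2^{-J}\exp(-2^{\beta J}).
$$
Computing covariances, we find:
\begin{equation}\label{IID}
\text{for each $\theta$, the vector }\bigl(\zeta_J(\theta+j\alpha)\bigr)_{0\le j<N_J}\text{ has the law of }(\tau_J\xi_j)_{0\le j<N_J}.
\end{equation}
For every $\ell$ we have $\sum_J\tau_J^2w_{J,\ell}\le\e^2e^{-2|\ell|^\beta}$. So we may realize the forcing as
$$
K=\overline K+\zeta'+\sum_{J\ge J_0}\zeta_J,
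$$
where $\zeta'$ is an independent Gaussian Fourier series whose coefficients have variances no larger than those of $\e\zeta$.

\subsection{Removing the noise}

\begin{prop}\label{PropMoment}
In the setting of Theorem \ref{ThmMain}, let $s:=1-\delta/3$. If $k_0$ is large enough, then with probability at least $1-\delta$ we have $\frac k2\le|K|\le3k$ everywhere and
\begin{equation}\label{Moment}
\liminf_{n\to\infty}\frac1n\int\log Z_n(K,\theta)\,d\theta\le-(1-\delta)\log k .
\end{equation}
\end{prop}

\begin{proof}
The norms $\|\zeta'\|_\infty$ and $\|\e\zeta\|_\infty$ have expectation at most $C$. So each exceeds $k/2$ with probability $O(1/k)$. Condition on a value of $\zeta'$ with $\|\zeta'\|_\infty\le k/2$, and let
$$
K^J:=\overline K+\zeta'+\sum_{J_0\le i<J}\zeta_i,\qquad\sigma_J^2:=\sum_{i\ge J}\tau_i^2 .
$$
Then $\tau_J\le\sigma_J\le2\tau_J\le1$, whence $\log(\sigma_J/\sigma_{J+1})\le C2^{\beta J}$. For $N\ge4$ set
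$$
y_J(N):=\log(A\sigma_J^{-4})+\E\int\log Z^{\sigma_J}_{N-2}(K^J,\theta)\,d\theta .
$$
By \eqref{Trivial} this is well defined in $(-\infty,\infty]$. By Lemma \ref{LemNoise}(1) and the invariance of $d\theta$, it is subadditive in $N$.

By \eqref{IID} and the identity $\sigma_J^2=\tau_J^2+\sigma_{J+1}^2$, for all $n\le N_J$ and all $\theta$,
\begin{equation}\label{Anneal}
\E\bigl[Z_n^{\sigma_{J+1}}(K^{J+1},\theta)\,\big|\,K^J\bigr]=Z_n^{\sigma_J}(K^J,\theta)=\E\bigl[Z_n(K,\theta)\,\big|\,K^J\bigr].
\end{equation}
We apply subadditivity, noting that $N_J$ divides $N_{J+1}$, and then Jensen's inequality to the first identity in \eqref{Anneal}. The result is
$$
\frac{y_{J+1}(N_{J+1})}{N_{J+1}}\le\frac{y_{J+1}(N_J)}{N_J}\le\frac{y_J(N_J)}{N_J}+\frac{4\log(\sigma_J/\sigma_{J+1})}{N_J}.
$$
The error terms are summable by \eqref{Summable}. Since $\frac k2\le|K^{J_0}|\le3k$, Lemma \ref{LemNoise}(2) gives $y_{J_0}(N)\le N\log(A\sigma_{J_0}^{-2})-s(N-2)\log k$. Hence for all $J\ge J_0$,
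\begin{equation}\label{yBound}
\frac{y_J(N_J)}{N_J}\le-s\log k+\frac{2}{N_{J_0}}\log k+2\log\frac1\e+C(J_0).
\end{equation}

Let $n_J:=N_J-2$, let $L:=\int\log(3+|K|)\,d\theta$, and let
$$
X_J:=\frac1{n_J}\int\log Z_{n_J}(K,\theta)\,d\theta+sL .
$$
By \eqref{Trivial}, $X_J\ge0$. Also $\E L\le\log k+C$. Jensen's inequality and the second identity in \eqref{Anneal} give $\E\int\log Z_{n_J}(K,\theta)d\theta\le y_J(N_J)$. So by \eqref{yBound} and Fatou's lemma,
$$
\E\liminf_JX_J\le\frac{2}{N_{J_0}}\log k+2\log\frac1\e+C(J_0).
$$
Put $\eta:=\delta/3$. Choose $J_0$ so that $2/N_{J_0}\le\eta^2/3$. Our assumption on $\e$ gives $2\log(1/\e)\le\frac13\eta^2\log k$. So for large $k$ the right-hand side is at most $\eta^2\log k$.

By Markov's inequality, $\liminf X_J\le\eta\log k$ outside an event of probability $\eta$. If in addition $\frac k2\le|K|\le3k$, then the left-hand side of \eqref{Moment} is at most $\eta\log k-s\log\frac k2$. For large $k$ this is at most $-(1-\delta)\log k$, and the total exceptional probability $\eta+O(1/k)$ is less than $\delta$.
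\end{proof}

From now on $K$ is a fixed smooth function which satisfies the conclusions of Proposition \ref{PropMoment}. The rest of the proof is deterministic.

\section{Step Two: From moments to measures}\label{SecMeasures}

\begin{prop}\label{PropLower}
For every ergodic $F$-invariant probability measure $\mu$,
$$
\liminf_{n\to\infty}\frac1n\int\log Z_n(K,\theta)\,d\theta\ge h_\mu(F)-(1+s)\lambda(\mu).
$$
\end{prop}

Together with \eqref{Moment} and $\lambda(\mu)\ge0$, this proves part (1) of Theorem \ref{ThmMain}. For the proof we surround typical orbits of $\mu$ by thin tubes, and add up their contributions to $Z_n$. Write $\lambda:=\lambda(\mu)$.

\begin{lem}\label{LemTube}
Let $\gamma>0$ be small. For $\mu$-a.e. $(\theta,z)$ and all large $n$, there is a set $T\subset\T^2$ of area at least $e^{-(\lambda+15\gamma)n}$ such that for all $z'\in T$,
$$
d(f_\theta^jz',f_\theta^jz)<e^{-\gamma n}\quad(0\le j\le n),\qquad\text{and}\qquad\|Df_\theta^n(z')\|\le e^{(\lambda+4\gamma)n}.
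$$
\end{lem}

\begin{proof}
The Oseledets--Pesin reduction theorem \cite{BP} gives matrices $C_j$ along the orbit such that $\frac1j\log\|C_j^{\pm1}\|\to0$, and such that $B_j:=C_{j+1}^{-1}Df_{K_j}(f^j_\theta z)C_j$ has the following form. If $\lambda=0$, then $\|B_j\|\le e^\gamma$. If $\lambda>0$, then $B_j$ is diagonal, and its entries have moduli within a factor $e^{\gamma}$ of $e^{\lambda}$ and $e^{-\lambda}$. In the second case we assume $\gamma<\lambda/10$.

For large $n$ we have $\|C_j^{\pm1}\|\le e^{\gamma n}$ for $0\le j\le n$. Let $r:=e^{-4\gamma n}$, and use the charts $u\mapsto f_\theta^jz+C_ju$ on the square $S:=[-r,r]^2$. In these charts the $j$-th map fixes the origin, and its derivative is $B_j+O(e^{3\gamma n}r)=B_j+o(1)$. Let $T$ be the set of points whose first $n$ iterates stay in the charts. The two displayed estimates hold on $T$.

It remains to bound the area. If $\lambda=0$, then in the initial chart $T$ contains the disc of radius $re^{-2\gamma n}$. If $\lambda>0$, then the image of a $1$-Lipschitz graph over $[-r,r]$ in $S$ contains another such graph, and horizontal lengths along it are stretched by at most $e^{\lambda+2\gamma}$. So $T$ meets every horizontal segment of $S$ in a set of length at least $2re^{-(\lambda+2\gamma)n}$. In both cases the bound follows from $|\det C_0|\ge e^{-2\gamma n}$.
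\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLower}]
The rotation is uniquely ergodic, so $\mu=\int\mu_\theta\,d\theta$. Let $\cP$ be a partition of $\T^2$ into congruent squares, viewed as a partition of $\T^d\times\T^2$. Averaging over translates of the grid, we can arrange that the $r$-neighborhood of $\partial\cP$ has $\mu$-measure $O(\sqrt r)$. The rotation has zero entropy, so the relative entropy $h':=h_\mu(F,\cP\,|\,\cH)$ tends to $h_\mu(F)$ as the mesh tends to zero.

Let $\cP^n:=\bigvee_{j<n}F^{-j}\cP$. Let $G_n$ be the set of $(\theta,z)$ such that:
\begin{itemize}
\item the set $T$ of Lemma \ref{LemTube} exists;
\item $d(f^j_\theta z,\partial\cP)>e^{-\gamma n}$ for $0\le j\le n$, so that $T$ lies in the atom $\cP^n(\theta,z)$;
\item $\mu_\theta(\cP^n(\theta,z))\le e^{-(h'-\gamma)n}$.
\end{itemize}
By the relative Shannon--McMillan--Breiman theorem \cite{Bo} and the choice of $\cP$, we have $\mu(G_n)\to1$. So $\mu_\theta(G_n)\ge\frac12$ on a set of $\theta$ whose measure tends to one.

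For such $\theta$, the set $G_n$ meets at least $\frac12e^{(h'-\gamma)n}$ atoms of $\cP^n$ in the fiber, and each of them contains a tube. Since $D_n$ is an entry of $Df^n_\theta$,
$$
Z_n(K,\theta)\ge\tfrac12\,e^{(h'-\gamma)n}\,e^{-(\lambda+15\gamma)n}\,e^{-s(\lambda+4\gamma)n}.
$$
For all other $\theta$, \eqref{Trivial} gives $\log Z_n(K,\theta)\ge-n\log(3k+3)$. Integrate over $\theta$. Then let $n\to\infty$, then $\gamma\to0$, and finally let the mesh of $\cP$ tend to zero.
\end{proof}

\begin{cor}\label{CorVolume}
If $\mu$ is ergodic and $h_\mu(F)=\lambda(\mu)$, then $\lambda(\mu)\ge(1-\delta)\log k$. This applies to almost every ergodic component of $m$.
\end{cor}

\begin{proof}
The first statement follows from \eqref{Main}. The second follows from Pesin's entropy formula for $m$ and Ruelle's inequality for its components.
\end{proof}

\section{Step Three: Hopf's argument and Ornstein theory}\label{SecHopf}

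Let $\kappa:=3k+3$, so that $|\phi_j'|+1\le\kappa$ and $|\phi_j''|\le\kappa$. We assume $k$ is large. Since $\delta\le\frac15$, the exponents in Corollary \ref{CorVolume} exceed $\frac34\log\kappa$. Obata \cite{Ob1,Ob2} used large exponents to obtain homoclinic relations for the standard map. We get them from the Green function of \eqref{Lin}, a tool which also appears in \cite{Sl}.

\subsection{Long stable curves}
Consider solutions $(x_j)_{j\ge0}$ of \eqref{Rec} on a half-line, for a sequence $(K_j)_{j\ge1}$ with $\frac k2\le|K_j|\le3k$. Call $(x_0,x_1)$ \emph{$a$-contracting} if \eqref{Lin} has a solution with $\psi_0=1$ and $|\psi_j|\le a\kappa^{-3j/4}$ for all $j\ge1$. A \emph{long stable curve} is a $C^1$ graph $x_1=x_1(x_0)$, over an interval of length $6\pi$, along which
$$
|dx_j/dx_0|\le2\kappa^{-3j/4}\quad\text{for all }j\ge1 .
$$
All its points are $2$-contracting.

\begin{lem}\label{LemCurves}
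\begin{enumerate}
\item Every $1$-contracting point is the midpoint of a long stable curve.
\item The preimage under $f_{K_1}$ of a long stable curve for $(K_j)_{j\ge2}$ contains a long stable curve for $(K_j)_{j\ge1}$.
\item There is a Lipschitz vector field $(1,p)$ on $\T^2$ such that every long stable curve is one of its integral curves.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\chi$ solve \eqref{Lin} with $\chi_0=0$ and $\chi_1=1$. Then $|\chi_j|\le\kappa^{j-1}$, and the Wronskian of $\chi$ and $\psi$ is one. So $G(i,j):=\chi_{\min(i,j)}\psi_{\max(i,j)}$ satisfies $G(0,j)=0$ and
$$
v_iG(i,j)-G(i-1,j)-G(i+1,j)=\delta_{ij}.
$$
Let $Q_j(w):=\phi_j(x_j+w)-\phi_j(x_j)-v_jw$. Then $Q_j(0)=0$ and $|Q_j'(w)|\le\kappa|w|$. The sequence $(x_j+w_j)$, with $w_0=t$, solves \eqref{Rec} provided that
\begin{equation}\label{Fixed}
w_i=t\psi_i-\sum_{j\ge1}G(i,j)Q_j(w_j)\qquad(i\ge1).
\end{equation}
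Use the norm $\|w\|:=\sup_j\kappa^{3j/4}|w_j|$. Checking the cases $j\le i$ and $j>i$, we find
$$
|G(i,j)|\,\kappa\cdot\kappa^{-3j/2}\le\kappa^{-3i/4}\kappa^{-j/2}.
$$
So on the ball $\|w\|\le20$, the sum in \eqref{Fixed} is a $C^1$ map whose derivative has norm at most $40\kappa^{-1/2}\le\frac12$. For $|t|\le3\pi$, the right-hand side of \eqref{Fixed} is therefore a contraction of this ball. Its fixed point is $C^1$ in $t$, vanishes at $t=0$, and satisfies $\|dw/dt\|\le2$.

(2) On the preimage, $x_0=\phi_1(x_1)-x_2(x_1)$. The domain of $x_2(\cdot)$ contains an interval of length $2\pi/3$ on which $|\re(K_1e^{ix})|\ge k/4$. There $|dx_0/dx_1|\ge k/4-3\ge\kappa^{3/4}$. So $x_0$ covers an interval of length $6\pi$, and the required bounds follow from the chain rule.

(3) Let $z,z'$ be $2$-contracting, with solutions $\psi,\psi'$. The quantity $W_j:=\psi_{j+1}\psi'_j-\psi_j\psi'_{j+1}$ tends to zero, and $W_j-W_{j-1}=(v_j-v_j')\psi_j\psi_j'$. Also $|v_j-v_j'|\le\kappa^j|z-z'|$. Hence
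$$
|\psi_1-\psi_1'|=|W_0|\le4\sum_{j\ge1}\kappa^{-j/2}\,|z-z'|\le|z-z'|.
$$
So $\psi_1$ is a well defined Lipschitz function on the set of $2$-contracting points. Let $p$ be a Lipschitz extension to $\T^2$.
\end{proof}

We apply this to the forward half-orbit $(x_{-1},x_0,x_1,\dots)$ of a point $(\theta,z)$, and also to the backward half-orbit $(x_0,x_{-1},x_{-2},\dots)$. In this way each fiber has long stable curves, and \emph{long unstable curves}, for which the roles of the two coordinates are exchanged. Each family is tangent to a Lipschitz vector field on the fiber.

In a given fiber, every long stable curve meets every long unstable curve. Indeed, both are graphs over intervals of length $6\pi$, with slope less than $\frac1{10}$. We can choose lifts so that the range of each function lies in the domain of the other, and then their composition has a fixed point.

Let $W^s(z)$ and $W^u(z)$ be the sets of points in the fiber of $z$ whose forward, respectively backward, orbits converge to that of $z$ at rate $O(2^{-|j|})$.

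Suppose $(\theta,z)$ is Lyapunov regular, with exponent larger than $\frac34\log\kappa$. The decaying solution of \eqref{Lin} satisfies $\kappa^{3j/4}|\psi_j|\to0$, so this sequence attains a maximum. This means that $f_\theta^nz$ is $1$-contracting for some $n\ge0$. We call such an $n$ a \emph{good time}. By Lemma \ref{LemCurves}(1) and (2), $W^s(z)$ contains a long stable curve. In the same way, $W^u(z)$ contains a long unstable curve.

By Corollary \ref{CorVolume}, for a.e. $\theta$ this applies to a.e. $z$. In the rest of this section we only consider such $\theta$.

\begin{lem}\label{LemHopf}
\begin{enumerate}
\item If $N\subset\T^2$ has zero area, then for a.e. $z$ the set $W^s(z)$ contains a long stable curve which meets $N$ in zero length. The same holds for $W^u(z)$ and long unstable curves.
\item If $\Gamma$ is a long unstable curve and $N\subset\Gamma$ has zero length, then $W^s(z)$ meets $\Gamma\setminus N$ for a.e. $z$.
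\end{enumerate}
\end{lem}

\begin{proof}
(1) The flow of a Lipschitz vector field consists of bi-Lipschitz maps. So by Fubini's theorem, the integral curve through almost every point meets a given null set in zero length. For each $n\ge0$, apply this in the fiber over $\theta+n\alpha$ to the set $f^n_\theta N$. Then take $n$ to be a good time for $z$, and pull back using Lemma \ref{LemCurves}(2).

(2) Let $\Phi^t$ be the flow of the stable vector field, and let $N':=\bigcup_{|t|\le6\pi}\Phi^t(N)$. This is the image of a planar null set under a Lipschitz map, so it has zero area. By (1), for a.e. $z$ the set $W^s(z)$ contains a long stable curve which is not contained in $N'$. This curve meets $\Gamma$. It cannot do so at a point of $N$, since it would then lie in $N'$.
\end{proof}

\subsection{The Bernoulli property}
Let $\cP$ be a partition of $\T^2$ into congruent squares, and let $\omega_j(\theta,z)$ be the square which contains $f_\theta^jz$. By the Borel--Cantelli lemma, for a.e. $(\theta,z)$ there is $c>0$ such that
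\begin{equation}\label{BC}
d(f_\theta^jz,\partial\cP)\ge c\,(3/2)^{-|j|}\quad\text{for all }j\in\Z .
\end{equation}
For such points, every $z'\in W^s(z)$ has the same symbols $\omega_j$ as $z$ for all large $j$. The same holds for $z'\in W^u(z)$ and all large $-j$. Write $\omega^-:=(\omega_j)_{j\le0}$ and $\omega^+:=(\omega_j)_{j\ge1}$.

\begin{lem}\label{LemTail}
The Pinsker $\sigma$-algebra of the factor generated by $\cP$ and $\cH$ equals $\cH$ mod $m$. For a.e. $\theta$, the process $\omega^+$ has a trivial tail under area.
\end{lem}

\begin{proof}
The rotation has zero entropy. So this Pinsker algebra equals both
$$
\bigcap_n\bigl(\cH\vee\sigma(\omega_j:j\ge n)\bigr)\quad\text{and}\quad\bigcap_n\bigl(\cH\vee\sigma(\omega_j:j\le-n)\bigr)
$$
mod $m$, see \cite{RS}. A set in it therefore has two Borel versions $B^+$ and $B^-$, where membership in $B^\pm$ depends only on $\theta$ and on the tail of $\omega^\pm$.

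Fix a typical $\theta$. The symmetric difference $N$ of $B^+$ and $B^-$ in this fiber has zero area. By Lemma \ref{LemHopf}(1), we can choose $z_1$ satisfying \eqref{BC}, and a long unstable curve $\Gamma\subset W^u(z_1)$ which meets $N$ in zero length. By Lemma \ref{LemHopf}(2), for a.e. $z$ there is a point $y\in W^s(z)\cap(\Gamma\setminus N)$. Then
$$
1_{B^+}(z)=1_{B^+}(y)=1_{B^-}(y)=1_{B^-}(z_1).
$$
So $B^+$ is trivial in almost every fiber, which proves the first statement.

It follows that for every cylinder set $B$, the functions $m(B\,|\,\cH\vee\sigma(\omega_j:j\ge n))$ converge almost everywhere to $m(B\,|\,\cH)$. There are countably many cylinders, so for a.e. $\theta$ this holds for all of them at once. This gives the second statement.
\end{proof}

\begin{lem}\label{LemProduct}
For a.e. $\theta$, the joint law of $(\omega^-,\omega^+)$ under area is absolutely continuous with respect to the product of its marginals.
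\end{lem}

\begin{proof}
Up to a null set, the fiber is a countable union of sets $E$ on each of which we can use one forward good time, one backward good time, and one constant $c$ in \eqref{BC}. Fix $E$. Transport the stable and unstable vector fields from the two good times to time zero. We get Lipschitz vector fields $Y^s,Y^u$ on the fiber. At points of $E$ they span the Oseledets directions, so there they are transverse.

Near such a point, label the integral curves of $Y^s$ by the position $a$ at which they cross a fixed transversal. Label those of $Y^u$ by $b$ in the same way. Then $|a(z)-a(z')|$ is comparable to the distance from $z'$ to the $Y^s$-curve through $z$, and likewise for $b$. By transversality, $(a,b)$ is a bi-Lipschitz chart on a small box $U$.

Suppose $z,z'\in E\cap U$ have the same label $a$. By Lemma \ref{LemCurves},
$$
d(f^j_\theta z,f^j_\theta z')\le C_E\,2^{-j}\operatorname{diam}U\qquad(j\ge0).
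$$
If $U$ is small enough, \eqref{BC} shows that $\omega^+(z)=\omega^+(z')$. Thus on $E\cap U$, the sequence $\omega^+$ is a function of $a$. Similarly, $\omega^-$ is a function of $b$.

The law of $(a,b)$ under area restricted to $E\cap U$ has a density on $\R^2$. So it is absolutely continuous with respect to the product of its marginals, and the same is then true for $(\omega^-,\omega^+)$. These marginals are dominated by the laws of $\omega^-$ and $\omega^+$ on the whole fiber. Countably many sets $E\cap U$ cover almost all of the fiber, and the lemma follows.
\end{proof}

We recall two facts from Thouvenot's relative version of Ornstein theory \cite{T1,T2,Ki}. Consider an ergodic automorphism with finite entropy, and a factor $\cH$. A finite partition, with associated process $(\omega_j)$, is \emph{very weak Bernoulli relative to $\cH$} if the following holds: the expected $\bar d$-distance between the law of $(\omega_1,\dots,\omega_N)$ given $\cH\vee\sigma(\omega^-)$ and its law given $\cH$ tends to zero as $N\to\infty$.
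\begin{itemize}
\item Such a partition is finitely determined relative to $\cH$.
\item If an increasing sequence of relatively finitely determined partitions generates together with $\cH$, then the system is the product of $\cH$ and a Bernoulli scheme.
\end{itemize}

\subsection*{Proof of Theorem \ref{ThmMain}}
Part (1) was proved in \S\ref{SecMeasures}.

Invariant sets belong to the Pinsker algebra. So by Lemma \ref{LemTail}, the factor generated by $\cP$ and $\cH$ is ergodic. Letting $\cP$ run over the dyadic grids, we see that $m$ is ergodic. The bound on $\lambda(m)$ is Corollary \ref{CorVolume}.

To prove (3), we derive the weak Bernoulli property from product structure and tail triviality, as in \cite{Le}; compare \cite{OW}. Fix a typical $\theta$, and let $\varrho$ be the density in Lemma \ref{LemProduct}. The density $\varrho_n$ of the pair $(\omega^-,(\omega_j)_{j\ge n})$ is a conditional expectation of $\varrho$ under the product measure. Under that measure $\omega^-$ and $\omega^+$ are independent, and $\omega^+$ has a trivial tail. So by the reverse martingale theorem, $\varrho_n\to\E[\varrho\,|\,\omega^-]=1$ in $L^1$.

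Let $b_n(\theta):=\|\varrho_n-1\|_1\le2$. Then $\int b_n\,d\theta\to0$. The expected $\bar d$-distance in the definition above is at most $n/N+\int b_n\,d\theta$, for every $n\le N$. So every dyadic grid is very weak Bernoulli relative to $\cH$, and (3) follows.

It remains to prove the uniqueness statement in (2). By Ruelle's inequality and Pesin's formula, the ergodic equilibrium measures of $-\log J_u$ are the ergodic $\mu$ with $h_\mu(F)=\lambda(\mu)$. For such $\mu$, Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LY} showed that the conditional measures on unstable manifolds are equivalent to length. So for $\mu$-a.e. $(\theta,z_1)$, the points of $W^u(z_1)$ which are not forward generic for $\mu$ form a set of zero length.

By Corollary \ref{CorVolume}, $W^u(z_1)$ contains a long unstable curve. Since $\mu$ projects to $d\theta$, we can choose $(\theta,z_1)$ so that Lemma \ref{LemHopf} holds at $\theta$, and almost every point of this fiber is generic for $m$. By Lemma \ref{LemHopf}(2), some point which is generic for $m$ is forward asymptotic to a point which is generic for $\mu$. Hence $\mu=m$. \hfill$\Box$

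\section{Concluding remarks}

\subsection{Inequality \eqref{Main} is sharp}\label{SecSharp}
The extremal measures come from the anti-integrable limit \cite{AA}, applied near the critical points of the kick. They exist for every forcing.

\begin{thm}\label{ThmSharp}
Suppose the rotation by $\alpha$ is minimal, and $\frac k2\le|K|\le3k$. Let $15\sqrt k\le R\le k/4$, and let $q$ be an integer with $1\le q\le R^2/(40k)$. Then $F$ has an ergodic measure $\mu$ with $h_\mu(F)=\log q$ and $|\lambda(\mu)-\log R|\le1$.
\end{thm}

\begin{proof}
Let $I_\theta$ be the arc on which $R\le\re(K(\theta)e^{ix})\le2R$ and $\im(K(\theta)e^{ix})\ge0$. Lift it measurably to an interval in $[0,3\pi]$. Its length is at least $R/(3k)$. On it, $\phi_\theta(x):=2x+\im(K(\theta)e^{ix})$ has derivative in $[R,2R+2]$. So $\phi_\theta(I_\theta)$ has length at least $R^2/(3k)$.

Since $R^2/(6\pi k)-4\ge R^2/(40k)$, there is a measurable integer $l(\theta)$ such that
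$$
2\pi(l(\theta)+a)+[0,6\pi]\subset\phi_\theta(I_\theta)\qquad(a=1,\dots,q).
$$
Let $\theta_j:=\theta+j\alpha$. For every $(a_j)\in\{1,\dots,q\}^\Z$, the system
$$
x_j=\phi_{\theta_j}^{-1}\bigl(x_{j-1}+x_{j+1}+2\pi(l(\theta_j)+a_j)\bigr),\qquad x_j\in I_{\theta_j},
$$
has a unique solution, because the right-hand side is a contraction in the supremum norm. The solution is an orbit of $F$, and this orbit determines $(a_j)$.

We obtain an injective equivariant map from the product of the rotation and the full $q$-shift. Let $\mu$ be the image of the product of $d\theta$ and the uniform Bernoulli measure. It is ergodic and has entropy $\log q$. Along its orbits $D_{j+1}/D_j\in[R-1,2R+3]$, which gives the bound on $\lambda(\mu)$.
\end{proof}

Every ergodic measure satisfies $h_\mu(F)\ge0$ and $\lambda(\mu)\le\log(3k+3)$. So Theorems \ref{ThmMain} and \ref{ThmSharp} give the following.

\begin{cor}\label{CorTriangle}
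In the setting of Theorem \ref{ThmMain}, if $k$ is large enough then with probability at least $1-\delta$, the set
$$
\Bigl\{\frac{(\lambda(\mu),h_\mu(F))}{\log k}:\mu\text{ ergodic}\Bigr\}
$$
is within Hausdorff distance $2\delta$ of the triangle $\{(x,y):0\le y\le2x-1,\ x\le1\}$.
\end{cor}

The measures in Theorem \ref{ThmSharp} are uniformly hyperbolic, and involve no cancellation in the derivative. So, to leading order, no pattern of tangencies produces a smaller exponent at a given entropy than simply staying near the critical points.

\subsection{The pressure of $-t\log J_u$}\label{SecPressure}
Let $P(t):=\sup\{h_\mu(F)-t\lambda(\mu):\mu\text{ ergodic}\}$. Maximizing $y-tx$ over the triangle gives:

\begin{cor}
On the event of Corollary \ref{CorTriangle}, for all $t\in\R$,
$$
\Bigl|\frac{P(t)}{\log k}-\max\Bigl\{1-t,\,-\frac t2\Bigr\}\Bigr|\le2\delta(1+|t|).
$$
\end{cor}

The limit freezes at $t=2$. In particular, there is no corner at $t=1$. A system with an elliptic island has $P(t)=0$ for all $t\ge1$.

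\subsection{Open cases}\label{SecOpen}
The proof uses the forcing only through \eqref{IID}: an orbit of the rotation does not return very close to itself, so the kicks at different times can be varied independently. An orbit of the unforced map can return exponentially close to itself, and then no smooth perturbation separates the two visits cheaply. We do not know how to control such orbits. So we do not know whether the unforced standard map, or a typical small smooth perturbation of it, satisfies \eqref{Main} for most large $k$.

The case of analytic forcing with a single frequency, $d=\beta=1$, also remains open. It is exactly the borderline case, in which the series \eqref{Summable} diverges for every $\alpha$.

\begin{thebibliography}{BXY}

\bibitem[AM]{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).

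\bibitem[AA]{AA} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990).

\bibitem[BP]{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge Univ. Press, 2007.

\bibitem[BC]{BC} P. Berger and P. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. 329 (2014).

\bibitem[BXY]{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).

\bibitem[Bo]{Bo} T. Bogensch\"utz, \emph{Entropy, pressure, and a variational principle for random dynamical systems}, Random Comput. Dynam. 1 (1992/93).

\bibitem[Ca]{Ca} L. Carleson, \emph{Stochastic behaviour of deterministic systems}, J. Econom. Behav. Organ. 16 (1991).

\bibitem[CGS]{CGS} G. Casati, I. Guarneri and D. Shepelyansky, \emph{Anderson transition in a one-dimensional system with three incommensurate frequencies}, Phys. Rev. Lett. 62 (1989).

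\bibitem[Cha]{Chan} J. Chan, \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. 17 (2008).

\bibitem[Chu]{Chu} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. 262 (2012).

\bibitem[DS]{DS} J. De Simoi, \emph{On cyclicity one elliptic islands of the standard map}, arXiv:1107.3518.

\bibitem[Du]{Du} P. Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).

\bibitem[Ki]{Ki} J. Kieffer, \emph{A simple development of the Thouvenot relative isomorphism theory}, Ann. Probab. 12 (1984).

\bibitem[KN]{KN} L. Kuipers and H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.

\bibitem[Le]{Le} F. Ledrappier, \emph{Sur la condition de Bernoulli faible et ses applications}, Lecture Notes in Math. 532, Springer, 1976.

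\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

\bibitem[Ob1]{Ob1} D. Obata, \emph{On the stable ergodicity of Berger--Carrasco's example}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[Ob2]{Ob2} D. Obata, \emph{Uniqueness of the measure of maximal entropy for the standard map}, Comment. Math. Helv. 96 (2021).

\bibitem[OAI]{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, 2026, github.com/openai/math.

\bibitem[OW]{OW} D. Ornstein and B. Weiss, \emph{On the Bernoulli nature of systems with some hyperbolic structure}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[Pe]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem[RS]{RS} V. Rokhlin and Ya. Sinai, \emph{Construction and properties of invariant measurable partitions}, Dokl. Akad. Nauk SSSR 141 (1961).

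\bibitem[Sa]{Sa} O. Sarig, \emph{Bernoulli equilibrium states for surface diffeomorphisms}, J. Mod. Dyn. 5 (2011).

\bibitem[Sl]{Sl} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem[T1]{T1} J.-P. Thouvenot, \emph{Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli}, Israel J. Math. 21 (1975).

\bibitem[T2]{T2} J.-P. Thouvenot, \emph{Remarques sur les syst\`emes dynamiques donn\'es avec plusieurs facteurs}, Israel J. Math. 21 (1975).

\end{thebibliography}

\end{document}
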